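\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fC}{\mathfrak C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
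\newcommand{\sC}{\mathsf C}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Cohomology of Second Frobenius Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group in characteristic $p$ greater than the Coxeter number.
We determine the $G$-modules $H^n(G_{(2)},k)$ for all $n$, in terms of the Koszul homology of the
normalized isospectral commuting variety and the coinvariant algebra of the Weyl group.
The central step is a computation of $H^*(G_{(1)},k[\fg])$. For large $p$, it follows that the
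cohomology of $G_{(2)}$ has a good filtration whose multiplicities are Betti numbers in characteristic $0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the cohomology of the Frobenius kernels $G_{(r)}$ of a simple algebraic group $G$ in
characteristic $p$. For $r=1$ and $p$ greater than the Coxeter number, E. Friedlander - B. Parshall \cite{FP} and
H. Andersen - J. Jantzen \cite{AJ} identified this cohomology in the 1980s with the coordinate algebra of the nilpotent
cone $\cN$. We carry out the computation for $r=2$, for every $G$ and under the same hypothesis on $p$.

Much is known about $H^*(G_{(r)},k)$ qualitatively. It is finitely generated by a theorem of E. Friedlander -
A. Suslin \cite{FS}, and its spectrum is homeomorphic to the scheme $V_r(G)$ of infinitesimal 1-parameter subgroups by
work of A. Suslin - E. Friedlander - C. Bendel \cite{SFB}. The latter description ignores nilpotent classes and $p$-th roots,
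so it does not determine individual cohomology groups. Explicit computation in height $>1$ is the
problem taken up in Friedlander's paper \cite{F}, our starting point. There, universal classes are used to construct a map
$\phi_{G,r}$ from a symmetric algebra to $H^*(G_{(r)},k)$ which bounds this cohomology from below, and the Heisenberg group is
treated up to $p$-power roots. The exact results for $r>1$ known to us concern $SL_2$ (\cite{AJ}, \cite{N}), certain Borel
subgroups \cite{KSTY}, or low cohomological degrees \cite{BNP}; see the survey \cite{B}.

To state our answer, let $\ft\subset\fg$ be the Lie algebra of a maximal torus, $W$ the Weyl group, and
$\sC=\oplus_b\sC_b$ its coinvariant algebra. Let $A$ be the coordinate algebra of the normalization of the
\emph{isospectral commuting variety}, which is the closure of
$$\{(g\ol x,\ g\ol y,\ \ol x,\ \ol y) : g\in G,\ \ol x,\ol y\in\ft\}\ \subset\ \fg\times\fg\times\ft\times\ft.$$
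This algebra is bigraded and carries an action of $G\times W$. Our main result, Theorem \ref{thm:main}, is an isomorphism of $G$-modules
\begin{equation}\label{eq:main}
H^n(G_{(2)},k)^{(-2)}\ \simeq\bigoplus_{2pa+2j-2b-i=n}\Hom_W\big(\sC_b,\ \Tor_i^{k[\ft\times\ft]}(A,k)_{a,j}\big).
\end{equation}
With one variable in place of two, these Tor groups would reduce to $k[\cN]$, the answer for $G_{(1)}$.

For large $p$, the modules on the right of (\ref{eq:main}) come from characteristic $0$, so that $p$ enters only through the
grading. Corollary \ref{cor:good} concludes that every $H^n(G_{(2)},k)^{(-2)}$ then has a good filtration. S. Donkin
conjectured such a property for all Frobenius kernels and all coefficient modules with a good filtration. W. van der Kallen
\cite{vdK} showed that it fails in that generality, but the case of trivial coefficients was left open.
As an illustration, Proposition \ref{prop:SLn} gives a closed formula for the Poincar\'e polynomial of
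$\Ext^*_{SL_n}(V^{(2)},V^{(2)})$, where $V$ is the natural module and $p$ is large.

Section \ref{sec:iso} is preparatory. It extends to characteristic $p$ a theorem of V. Ginzburg \cite{Gi} which
expresses $A$ as the cohomology of a Koszul complex. The idea of obtaining the necessary vanishing from the noncommutative
Springer resolution comes from O. Propp's work on the coherent Springer sheaf \cite{P}. Closely related Cohen-Macaulay
results in characteristic $p$ are due to J. Sempliner - X. Yang \cite{SY}. In Section \ref{sec:dR}, we realize a Frobenius
pull-back of $A$ as equivariant de Rham cohomology, and we split truncations of the underlying complexes by the method of
P. Deligne - L. Illusie \cite{DI} as refined by P. Achinger - J. Suh \cite{AS}.

The main step is taken in Section \ref{sec:sigma}. We exhibit $H^*(G_{(1)},k[\fg])$ as a direct summand of
this de Rham cohomology, and identify the summand with the sign component for $W$ (Theorem \ref{thm:kg}). In particular,
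$H^*(G_{(1)},k[\fg])$ vanishes in all odd degrees; degree $1$ is a theorem of R. Tange \cite{Ta}. The argument was suggested by
the relation in characteristic $0$ between the Harish-Chandra system and the Springer sheaf, found by R. Hotta -
M. Kashiwara \cite{HK} and developed in \cite{Gi}, \cite{Gu}. Section \ref{sec:G2} passes from $k[\fg]$ to $k[\cN]$, and then to
$G_{(2)}$ by a theorem of P. Achar - S. Riche \cite{AR}. We do not determine all products in $H^*(G_{(2)},k)$, and we do not treat
$r>2$; see Section \ref{sec:questions}.

Throughout, $k$ is algebraically closed of characteristic $p$, and $G$ is simple and simply connected of rank $\ell$,
with Coxeter number $h<p$. We fix a Borel subgroup $B=TU$ with Lie algebra $\fb=\ft\oplus\fu$, set $N=\dim\fu$, and let
$\Delta\in k[\ft]$ be the product of the roots of $\fu$. We use freely the following consequences of $p>h$ (see \cite{J2}). The order
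of $W$ is prime to $p$ and the Killing form $\kappa$ is non-degenerate. The algebra $J=k[\fg]^G=k[\ft]^W$ is polynomial on
$\ell$ generators. Both $k[\fg]$ and $k[\ft]$ are free over $J$, with $k[\fg]\otimes_Jk=k[\cN]$ and $k[\ft]\otimes_Jk=\sC$.
Linear duals are written $V^\#$, Frobenius twists $V^{(r)}$, and canonical truncations $\tau$.

\section{The isospectral commuting variety}
\label{sec:iso}

This section supplies the commutative algebra in which our answer is expressed. Let $X=G\times^B\fb$, with its maps
$\pi:X\to\fg$ and $X\to\fb/\fu=\ft$. Recall from \cite[\S3.4]{BMR} that
\begin{equation}\label{eq:kX}
R\Gamma(X,\cO_X)\ =\ k[X]\ =\ k[\fg]\otimes_Jk[\ft].
\end{equation}

\begin{defn}
Set $P=k[\fg\times\fg]$, and map $G/T\times\ft\times\ft$ to $\fg\times\fg$ by $(gT,\ol x,\ol y)\mapsto(x,y)=(g\ol x,g\ol y)$.
Let $A$ be the integral closure of $P$ in the function field of $G/T\times\ft\times\ft$. It contains $k[\ft\times\ft]$,
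and $W$ acts on it $P$-linearly, commuting with $G$. We write $A_{a,j}$ for the part of degree $a$ in $x$ and degree $j$ in $y$.
Let $\ol A$ be the quotient of $A$ by the coordinates of $\ol y$, and set
$$\cT_i\ =\ \Tor_i^{k[\ft\times\ft]}(A,k).$$
We always regard $A$ and $\ol A$ as $k[\ft]$-algebras by means of $\ol x$.
\end{defn}

An element of $\fg$ is called regular if its centralizer has dimension $\ell$. We need the following standard estimates.

\begin{lemma}\label{lem:dim}
The variety $\fC\subset\fg\times\fg$ of commuting pairs has dimension $\dim\fg+\ell$. The pairs with $y$ nilpotent form a subset of
dimension $\dim\fg$. The pairs with neither $x$ nor $y$ regular form a subset of dimension at most $\dim\fg+\ell-2$.
\end{lemma}

\begin{proof}
The space $\fg$ is a finite union of sets $G\cdot(\mathfrak z^\circ+e)$. Here $e$ is a nilpotent element of a Levi subalgebra
$\mathfrak l$, and $\mathfrak z^\circ$ consists of the central elements of $\mathfrak l$ with centralizer exactly $\mathfrak l$.
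Since centralizers are smooth \cite[\S2]{J2}, the commuting pairs with $x$ in such a set form an irreducible set of dimension
$\dim\fg+\dim\mathfrak z^\circ$. This gives the first assertion and, by symmetry, the second.
The dimension exceeds $\dim\fg+\ell-2$ only if $\mathfrak l$ has semisimple rank at most $1$. Then $x$ is regular unless
that rank is $1$ and $e=0$. In this last case the dimension is $\dim\fg+\ell-1$, and $y$ is regular on a dense open subset.
\end{proof}

For a section $v$ of a vector bundle $\cV$, let $\Kos(v)=\Lambda^*\cV^\#$ be its Koszul complex, placed in degrees $\leq0$.
We shall repeatedly use the following \emph{reduction}: if $\cV'\subset\cV$ is a subbundle and the image of $v$ in $\cV/\cV'$ is a regular
section with zero scheme $S$, then $\Kos(v)$ is quasi-isomorphic to the Koszul complex of the section $v|_S$ of $\cV'|_S$.

A $B$-module $M$ determines a vector bundle $\ul M$ on any scheme over $G/B$. Set
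$$Z=G\times^B(\fb\times\fb),\qquad\ol Z=G\times^B(\fb\times\fu).$$
Let $\cK$ be the Koszul complex of the section $[x,y]$ of $\ul\fu$ on $Z$, with generators in bidegree $(1,1)$, and let $\ol\cK$ be its restriction to $\ol Z$.
Over $\bC$, the following proposition is due to Ginzburg \cite{Gi}.

\begin{prop}\label{prop:A}
\begin{enumerate}
\item $R\Gamma(Z,\cK)\simeq A$ and $R\Gamma(\ol Z,\ol\cK)\simeq\ol A$, both in cohomological degree $0$.
\item $A$ is a finite Cohen-Macaulay $P$-module of dimension $\dim\fg+\ell$, on which the coordinates of $\ol y$ form a
regular sequence. Hence $\cT_i=\Tor_i^{k[\ft]}(\ol A,k)$.
\item $A_{*,0}=\ol A_{*,0}=k[X]$, and the coordinates of $y$ generate the algebra $A[\Delta^{-1}]$ over $k[X][\Delta^{-1}]$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\mathbf A=R\Gamma(Z,\cK)$. Its cohomology modules are finite over $P$ and supported on $\fC$. We first show that they
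vanish in positive degrees. By the graded Nakayama lemma, it suffices to prove this for
\begin{equation}\label{eq:fiber}
R\Gamma(\ol Z,\ \ol\cK\otimes^L_{k[\fg]}k),
\end{equation}
the derived fiber of $\mathbf A$ at $x=0$, $\ol y=0$. We claim that (\ref{eq:fiber}) is the Hochschild homology complex
$R\Gamma(\tN,L\delta^*\delta_*\cO)$ of $\tN=G\times^B\fu$, where $\delta$ is the diagonal. This suffices. Indeed, $\tN$ has a tilting generator for
$p>h$ by \cite[Thm 1.5.1]{BM}. By Morita invariance \cite{K}, its Hochschild homology is therefore that of an
ordinary algebra, and so lies in cohomological degrees $\leq0$.

To prove the claim, pull back $\delta_*\cO$ along the map $G\times\tN\to\tN\times\tN$, $(g,v)\mapsto(v,gv)$.
The composite map to $G/B\times G/B$ is smooth, and the preimage of the diagonal of $G/B$ is $Z_{gp}=G\times^B(B\times\fu)$.
The diagonal of $\tN$ is cut out in $\tN\times_{G/B}\tN$ by a regular section of $\ul\fu$. Thus the derived pull-back is the
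Koszul complex $\cK_{gp}$ of the section $y-\Ad_b(y)$ on $Z_{gp}$, and the fiber of $\cK_{gp}$ over $1\in G$ is
$L\delta^*\delta_*\cO$.

Define an equivariant map $\lambda:G\to\fg$ by $\kappa(\lambda(g),\xi)=\operatorname{trace}(\Ad_g\circ\ad_\xi)$. Then
$\lambda(1)=0$, $d\lambda_1$ is the identity, and $\lambda(B)\subset\fu^\perp=\fb$. For $b\in B$, the linear map
$\theta_b(v)=d\lambda_b(v\cdot b)$ sends $\fu$ into $\fb^\perp=\fu$, and $\theta_1$ is the identity.
Differentiating the equivariance of $\lambda$ gives
$$\theta_b(y-\Ad_b(y))\ =\ [y,\lambda(b)].$$
So $\lambda$ induces a map $Z_{gp}\to\ol Z$ which is \'etale along $\{b=1\}$, carries this subscheme isomorphically
onto $\{x=0\}$, and pulls $\ol\cK$ back to $\cK_{gp}$ in a neighborhood of it. The two derived fibers are
therefore isomorphic, as claimed.

Next, $Z$ is smooth of dimension $3N+2\ell$ with $\omega_Z=\det\ul\fu^\#$, so that
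$\mathcal Hom(\cK,\omega_Z)=\cK[-N]$. Duality for the proper map $Z\to\fg\times\fg$ gives
$$\mathbf A\ \simeq\ R\Hom_P(\mathbf A,P)[2N].$$
Since $\mathbf A$ lies in degrees $\leq0$ and $\fC$ has codimension $2N$, the right side lies in degrees $\geq0$.
Thus $\mathbf A$ is an algebra $A'$ in degree $0$, and $\Ext_P^i(A',P)=0$ for $i\neq2N$. Hence $A'$ is Cohen-Macaulay of
dimension $\dim\fg+\ell$.

If $x\in\fb$ is regular, then $\ad_x:\fb\to\fu$ is surjective. Consequently, where $x$ or $y$ is regular, $\cK$
resolves the structure sheaf of a smooth scheme $Z^\circ$. This scheme is irreducible, being the union of two intersecting open subsets each
of which is a vector bundle over an open subset of $X$. The locus in $Z^\circ$ where $x$ is regular semisimple is
$G/T\times\ft^{reg}\times\ft$. Lemma \ref{lem:dim} and the Cohen-Macaulay property give $A'=\Gamma(Z^\circ,\cO)$. This ring is
finite over $P$ and integrally closed in the function field of $Z^\circ$, so $A'=A$.

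The vanishing of $\ol y$ forces $y$ to be nilpotent. By Lemma \ref{lem:dim}, the $\ell$ coordinates of $\ol y$ therefore form a regular
sequence on $A$, which completes (1) and (2). For (3), the part of $\cK$ of degree $0$ in $y$ is $\cO_X$, and
$G/T\times\ft^{reg}\times\ft$ is closed in the affine variety $(G/T\times\ft^{reg})\times\fg$.
\end{proof}

\section{Equivariant de Rham cohomology}
\label{sec:dR}

We use a concrete model for de Rham cohomology equivariant under $G_{(1)}$; compare B. Totaro's treatment of quotient stacks \cite{To}.

\begin{defn}
A \emph{Cartan complex} is a bounded below complex $E$ of restricted $\fg$-modules with operators $\iota_\xi$ of degree $-1$,
linear in $\xi\in\fg$, such that
$$\iota_\xi^2=0,\qquad[\eta,\iota_\xi]=\iota_{[\eta,\xi]},\qquad d\iota_\xi+\iota_\xi d=\xi.$$
Equivalently, $E$ is a dg comodule over the de Rham complex $\Omega$ of $G_{(1)}$, the finite dimensional dg Hopf algebra dual to
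$\Lambda^*\fg\rtimes u(\fg)$. Let $\Cob(E)$ be the total complex of the cobar construction
$s\mapsto\Omega^{\otimes s}\otimes E$, and let $\bH(E)$ be its cohomology.
\end{defn}

The functor $\Cob$ preserves quasi-isomorphisms, and $\bH(E)$ is naturally a module over $\bH(k)$.
For a $G_{(1)}$-module $M$, the Chevalley-Eilenberg complex $\CE(M)=\Hom(\Lambda^*\fg,M)$ is a Cartan complex.

\begin{lemma}\label{lem:Shapiro}
Projection to form degree $0$ is a quasi-isomorphism from $\Cob(\CE(M))$ to the Hochschild complex $C^*(G_{(1)},M)$.
\end{lemma}

\begin{proof}
If we forget $d$, then $\CE(M)$ is the $\Lambda^*\fg\rtimes u(\fg)$-module coinduced from $M$. By Shapiro's lemma, the projection is
a quasi-isomorphism for the cobar differential alone. Now filter by form degree.
\end{proof}

Let $Y=G\times^U\fb$, a $T$-torsor $\varpi:Y\to X$. Consider three sheaves of Cartan complexes on $X$:
$$\cE_0=\Omega^*_{X/\ft},\qquad\cE_1=(\varpi_*\Omega^*_{Y/\ft})^T,\qquad\cE_2=\CE(\cO_X).$$
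Set $E_i=R\Gamma(X,\cE_i)$. We compute $R\Gamma$ by the Godement resolution, so that the $E_i$ are again Cartan complexes.
For $i=0,1$ we have $\cE_i=\Lambda^*\cV_i^\#$, where the bundles $\cV_i$ of vector fields fit in exact sequences
\begin{equation}\label{eq:V}
0\to\ul\fu\to\cV_0\to\ul{\fg/\fb}\to0,\qquad0\to\ul\fu\to\cV_1\to\ul{\fg/\fu}\to0.
\end{equation}
Up to sign, the infinitesimal action $\fg\otimes\cO_X\to\cV_i$ lifts the projection to the quotient in (\ref{eq:V}), and on the kernel
of that projection it is $\ad_x$.

The grading which comes from scaling $x$ will be called \emph{polynomial degree}. For a graded $k[\ft]$-module $M$, set
$$F^*M\ =\ k[\ft]\otimes_{k[\ft]^{(1)}}M^{(1)},$$
where $f\otimes m$ has polynomial degree $\deg f+p\deg m$. For a scheme $V$ over $\ft$, set $V'=V^{(1)}\times_{\ft^{(1)}}\ft$.
We identify the topological spaces of $V$ and $V'$ by the relative Frobenius map.

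\begin{prop}\label{prop:dR}
We have $\bH(k)=S^*(\fg^{\#(1)}[2])$, and
$$\bH(E_0)\ \simeq\ F^*A,\qquad\bH(E_1)\ \simeq\ F^*\ol A,$$
where degree $j$ in $y$ corresponds to cohomological degree $2j$. These isomorphisms respect polynomial degree and the actions
of $G(k)$ and $F^*k[X]$. The generators of $\bH(k)$ act as the coordinates of $y$, and $\cE_0\subset\cE_1$ induces the quotient map.
\end{prop}

\begin{proof}
Since $\Omega$ is finite dimensional, $\Cob$ commutes with $R\Gamma$. Let $\Fil_j\subset\Cob(E_i)$ be obtained by applying
$\tau_{\leq j}$ to each complex of sheaves $\Omega^{\otimes s}\otimes\cE_i$.

The complex $\Omega^{\otimes s}\otimes\cE_0$ is the restriction to $1\times X'\subset(G^s\times X)'$ of the de Rham complex of
$G^s\times X$ over $\ft$. The same holds for $\cE_1$, using $T$-invariant forms on $G^s\times Y$.
The terms and the cohomology sheaves of these de Rham complexes are locally free, so the Cartier isomorphism survives the restriction.
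It identifies the cohomology of $\Omega^{\otimes s}\otimes\cE_i$ with
$\Lambda^*(\fg^{\#(1)})^{\otimes s}\otimes\Lambda^*(\cV_i')^\#$, where $\cV_i'$ is the bundle on $X'$ corresponding to $\cV_i$.
By naturality, as $s$ varies this is the cobar complex of an exterior coalgebra, with coaction given by the infinitesimal action.
It projects quasi-isomorphically, and compatibly with products, to the Koszul complex
$$S^*(\fg^{\#(1)})\otimes\Lambda^*(\cV_i')^\#.$$
Here $S^m\otimes\Lambda^{j-m}$ contributes to $\Fil_j/\Fil_{j-1}$ in total degree $j+m$. The same argument for a point computes $\bH(k)$.

The displayed complex is the twist of $\Kos(v_i)$, where $v_i$ is the section of $\cV_i$ on $X\times\fg$ given by the action of $y\in\fg$.
Reduction along (\ref{eq:V}) turns $\Kos(v_0)$ into $\cK$ and $\Kos(v_1)$ into $\ol\cK$.
By Proposition \ref{prop:A} and the exactness of $F^*$, the complex $\Fil_j/\Fil_{j-1}$ has cohomology only in degree $2j$,
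where it is $F^*A_{*,j}$, respectively $F^*\ol A_{*,j}$. Hence $\Fil_j\simeq\tau_{\leq2j}\Cob(E_i)$, and the assertions follow.
\end{proof}

We also need information about the complex $\Cob(E_1)$ itself. Let $\bW$ be the ring of Witt vectors of $k$ of length $2$.
The abstract group $\Pi=G(\bW)\times k^\times$ acts on our complexes through $G(k)$ and scaling. Let $\cD$ be the
derived category of $J$-modules with a compatible action of $\Pi$. The proof below is that of \cite{AS}, arranged to be equivariant.

\begin{prop}\label{prop:split}
For every $c$, the complex $\tau_{[2c,\,2c+2p-4]}\Cob(E_1)$ is isomorphic in $\cD$ to the direct sum of its shifted cohomology modules.
\end{prop}

\begin{proof}
Let $V=G^s\times Y$. The integral forms of our schemes give a lift $\widetilde V\to\widetilde\ft$ over $\bW$. Lifting the
Frobenius map of $\ft$ by raising integral coordinates to the $p$-th power, we also obtain a lift $\widetilde V'\to\widetilde\ft$ of $V'$.
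The simplicial structure maps lift to $\widetilde V$ and $\widetilde V'$. So does the action of $\Pi$, where $G(\bW)$ conjugates
$G^s$ and $k^\times$ acts through Teichm\"uller representatives. The construction which follows is natural for all these maps.

Set $\cQ=\cO_{\widetilde V'}\times_{\cO_V}\cO_{\widetilde V}$. This is a square-zero extension of $\cO_{\widetilde V'}$ by
$p\cO_{\widetilde V}\simeq\cO_V$. Since $\widetilde V'$ is smooth over $\widetilde\ft$, the sheaf
$M=\Omega^1_{\cQ/\widetilde\ft}\otimes_\cQ\cO_{V'}$ fits in an exact sequence of vector bundles on $V'$,
$$0\to\cO_V\to M\to\Omega^1_{V'/\ft}\to0.$$
The derivation $(f,g)\mapsto dg/p$ of $\cQ$ defines a map from $M$ to the closed 1-forms on $V$. It extends $d$ on $\cO_V$, and it induces
the inverse Cartier map on the quotient. We obtain a map of dg $\cO_{V'}$-algebras
$$L=S^*(\cO_V)\otimes\Lambda^*(M)\ \longrightarrow\ \Omega^*_{V/\ft},$$
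where the differential of $L$ extends the inclusion $\cO_V\subset M$.

Let $L_j=\oplus_mS^m\otimes\Lambda^{j-m}$, a subcomplex of $L$ in degrees $0,\ldots,j$. Locally, $L_j$ is the sum over $w$ of the complexes
$DR_w\otimes\Omega^{j-w}_{V'/\ft}[w-j]$, where $DR_w$ is the weight $w$ part of the de Rham complex of a polynomial algebra over $\cO_{V'}$.
The complex $DR_w$ is exact unless $p$ divides $w$, and its cohomology lies in degrees $\leq w/p$.
So the terms with $w>0$ contribute cohomology only in degrees $\leq j-p+1$. Thus for $c\leq j\leq c+p-2$ the composite
$$\tau_{\geq c}L_j\ \to\ \tau_{[c,j]}\Omega^*_{V/\ft}\ \to\ \mathcal H^j(\Omega^*_{V/\ft})[-j]$$
is a quasi-isomorphism. The same holds after restriction to $1\times Y'$.

Push forward to $X$, totalize over $s$, and apply $R\Gamma$. We find that
$\Fil_j/\Fil_{c-1}\to\Fil_j/\Fil_{j-1}$ has a section in $\cD$, where $\Fil$ is formed from $\varpi_*\Omega^*_{Y/\ft}$.
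The same is then true for its direct summand $\cE_1$. For $\cE_1$, the map in question is
$\tau_{[2c,2j]}\Cob(E_1)\to\bH^{2j}(E_1)[-2j]$. The sum of these sections is the required isomorphism.
\end{proof}

\section{The map $\sigma:H^*(G_{(1)},k[\fg])\to F^*\ol A$}
\label{sec:sigma}

In this section we compute $H^*(G_{(1)},k[\fg])$. Call a Cartan complex $E$ a \emph{Cartan module} if it is a dg module over
$J\otimes\Omega^*_\fg$ and the action map is a map of Cartan complexes; here $J$ is a trivial Cartan complex in degree $0$.
The $E_i$ are Cartan modules, and so are $\CE(k[\fg])$ and $\CE(k[X])$.
Evaluating forms on the vector fields of the action gives a map of sheaves of Cartan modules $\Phi:\cE_1\to\cE_2$.

\begin{lemma}\label{lem:Psi}
There is a unique map of sheaves of Cartan modules $\Psi:\cE_2\to\cE_1$ such that $\Phi\Psi$ is multiplication by $\Delta$.
\end{lemma}

\begin{proof}
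The bundles $\fg\otimes\cO_X$ and $\cV_1$ have the same rank. By (\ref{eq:V}), the action map between them has determinant
$\pm\det(\ad_x|_\fu)=\pm\Delta$. The components of $\Phi$ are the exterior powers of its transpose, so they are injective with
cokernels killed by $\Delta$. Since $\Delta$ comes from $\ft$, multiplication by $\Delta$ commutes with all the structure maps. So does
$\Psi=\Phi^{-1}\Delta$.
\end{proof}

Let $\epsilon=|W|^{-1}\sum_w\sgn(w)w$. Since $\epsilon k[\ft]=\Delta J$, (\ref{eq:kX}) provides a $G$-equivariant, $k[\fg]$-linear map
$\Delta^{-1}\epsilon:k[X]\to k[\fg]$ sending $\Delta$ to $1$. Consider the following maps of Cartan modules:
\begin{equation}\label{eq:zigzag}
\begin{aligned}
\sigma&:\ \CE(k[\fg])\longrightarrow E_2\xrightarrow{\ \Psi\ }E_1,\\
\rho&:\ E_1\xrightarrow{\ \Phi\ }E_2\xleftarrow{\ \sim\ }\CE(k[X])\xrightarrow{\ \Delta^{-1}\epsilon\ }\CE(k[\fg]).
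\end{aligned}
\end{equation}
After inverting the backward arrow, we have $\rho\sigma=1$. By Lemma \ref{lem:Shapiro}, the complex $C^*(G_{(1)},k[\fg])$ is therefore a retract of
$\Cob(E_1)$ in $\cD$, up to a shift of polynomial degree by $N$.

It remains to identify the idempotent $\sigma\rho$ of $F^*\ol A$. We cannot simply invert $\Delta$, because $\ol A$ has $\Delta$-torsion.
Instead we lift the idempotent to the torsion-free module $F^*A$, by reconstructing $E_0$ functorially from $E_1$.

Let $x_i$ be linear coordinates on $\fg$, and let $z_i$ be the dual basis of $\fg$. For a Cartan module $E$, set
$$DE\ =\ \Big(k[z]\otimes E,\quad d+\sum_iz_i\,dx_i\Big).$$
The operators $z_i$ and $x_i+\partial/\partial z_i$ commute with this differential. Thus $DE$ is the complex of modules over the Weyl algebra associated to $E$.

\begin{lemma}\label{lem:flat}
There is a functor $E\mapsto E^\flat$ from Cartan modules to Cartan complexes of $J$-modules, with a natural map $E^\flat\to E$, such that:
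\begin{enumerate}
\item if $E\to\widetilde E$ induces isomorphisms $H^i(DE)\simeq H^i(D\widetilde E)$ for $i\leq2N$, then $E^\flat\to\widetilde E^\flat$ is a quasi-isomorphism;
\item if $H^i(DE)=0$ for $i>2N$, then $E^\flat\to E$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\Lambda^*(\zeta)\otimes k[z]$ be the Koszul resolution of $k$, where the $\zeta_i$ span a second copy of $\fg$ in degree $-1$ and
$d\zeta_i=z_i$. The operators $\iota_\xi=\sum_i(\xi\cdot\zeta_i)\,\partial/\partial z_i$ make $K$ a Cartan complex. The augmentation
$K\otimes E\to E$ is a quasi-isomorphism of Cartan complexes.

Consider the $\fg$-invariant unit $\gamma=\prod_i(1+\zeta_i\,dx_i)$ of $K\otimes\Omega^*_\fg$. Any derivation $\partial$ satisfies
$\partial\gamma=\gamma\cdot\partial(\sum_i\zeta_i\,dx_i)$. Using also the invariance of $\sum_i\zeta_ix_i$, we find on $K\otimes E$ that
$$\gamma^{-1}d\gamma=d_E+\sum_iz_i\,dx_i+\sum_iz_i\frac{\partial}{\partial\zeta_i},\qquad
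\gamma^{-1}\iota_\xi\gamma=\iota_\xi^E+\sum_i(\xi\cdot\zeta_i)\Big(x_i+\frac{\partial}{\partial z_i}\Big).$$
Both operators preserve $\Lambda^*(\zeta)\otimes\tau_{\leq2N}DE$, because $z_i$ and $x_i+\partial/\partial z_i$ are chain maps of $DE$ and
$\iota^E_\xi$ lowers degree. Hence
$$E^\flat\ =\ \gamma\cdot\big(\Lambda^*(\zeta)\otimes\tau_{\leq2N}DE\big)$$
is a Cartan subcomplex of $K\otimes E$. Both assertions follow by filtering by degree in $\zeta$.
\end{proof}

\begin{lemma}\label{lem:D}
The complex $DE_0$ has cohomology only in degree $2N$. The map $DE_0\to DE_1$ is an isomorphism on cohomology in degrees $\leq2N$.
The map $D\CE(k[X])\to DE_2$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Filter $DE_0$ by degree in $z$ minus form degree. This increasing filtration is exhaustive and bounded below. The associated graded
complex is $R\Gamma$ of $k[z]\otimes\Omega^*_{X/\ft}$ with differential $\sum_iz_i\,dx_i$. View $z$ as a point of $\fg$ by means of $\kappa$.
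Then this differential is exterior multiplication by the section $v=d\kappa(z,\pi(-))$ of $\cV_0^\#$ on $X\times\fg$.
Dualizing (\ref{eq:V}) gives
$$0\to\ul\fu\to\cV_0^\#\to\ul{\fg/\fb}\to0.$$
So $\cV_0^\#$ has rank $2N$ and trivial determinant, and our complex is $\Kos(v)[-2N]$.
The image of $v$ in $\ul{\fg/\fb}$ is the class of $z$, whose zero scheme is $Z$. On $Z$ we have $v=\pm[x,z]$, because
$\kappa(z,[\xi,x])=\kappa([x,z],\xi)$. Thus $\Kos(v)$ reduces to $\cK$, and the first assertion follows from Proposition \ref{prop:A}.

Locally, $\cE_1$ is the exterior algebra over $\cE_0$ on the closed invariant 1-forms of $T$. So $\cE_1/\cE_0$ has a finite filtration by
dg $\cE_0$-submodules with quotients $\cE_0\otimes\Lambda^i\ft^\#[-i]$, $i\geq1$. By the first assertion, $D(E_1/E_0)$ has cohomology
only in degrees $>2N$. This proves the second assertion. The third follows from (\ref{eq:kX}) by filtering by form degree.
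\end{proof}

We let $W$ act diagonally on the two tensor factors of $F^*A$ and of $F^*\ol A$.

\begin{thm}\label{thm:kg}
The map $\sigma$ induces an isomorphism
$$H^*(G_{(1)},k[\fg])\ \xrightarrow{\ \sim\ }\ \epsilon\,F^*\ol A$$
of modules over $G$, $J$ and $P^{(1)}$. It raises polynomial degree by $N$ and sends $H^{2j}$ to the part of degree $j$ in $y$.
In particular, $H^*(G_{(1)},k[\fg])$ vanishes in odd degrees and is a Cohen-Macaulay ring of dimension $\dim\fg$.
\end{thm}

\begin{proof}
We must show that $\sigma\rho=\epsilon$ on $\bH(E_1)=F^*\ol A$. By Lemmas \ref{lem:flat} and \ref{lem:D}, the maps
$E_0\leftarrow E_0^\flat\to E_1^\flat$ are quasi-isomorphisms. They identify the natural map $\bH(E_1^\flat)\to\bH(E_1)$ with the
surjection $F^*A\to F^*\ol A$. By the same lemmas, $(-)^\flat$ takes the backward arrow of (\ref{eq:zigzag}) to a quasi-isomorphism.
Applying $(-)^\flat$ to (\ref{eq:zigzag}), we thus obtain an endomorphism $e$ of $F^*A$ which lifts $\sigma\rho$ and is linear over $J$ and $\bH(k)$.

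In cohomological degree $0$, both $F^*A$ and $F^*\ol A$ are the $W$-stable subalgebra $F^*k[X]$ of $k[X]$. There $\Phi$ is the inclusion and
$\Psi$ is multiplication by $\Delta$, so that $e=\Delta\cdot\Delta^{-1}\epsilon=\epsilon$. Now $\epsilon$ is also linear over $J$ and $\bH(k)$.
By Proposition \ref{prop:A}(3), the degree $0$ part generates $F^*A$ over $\bH(k)$ once $\Delta^2\in J$ is inverted. Therefore the image of
$e-\epsilon$ is $\Delta$-torsion. But $F^*A$ has no $\Delta$-torsion, since $A$ is a domain and $F^*$ is exact. Hence $e=\epsilon$, and so $\sigma\rho=\epsilon$.

The map $\sigma$ is linear over $J$ and over $P^{(1)}=k[\fg]^{(1)}\otimes\bH(k)$, and it commutes with $G(k)$. Finally, $F^*\ol A$ is free of finite rank
over $\ol A^{(1)}$. By Proposition \ref{prop:A}(2), its summand $\epsilon F^*\ol A$ is a finite Cohen-Macaulay $P^{(1)}$-module of dimension $\dim\fg$.
\end{proof}

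\section{The cohomology of $G_{(2)}$}
\label{sec:G2}

We first restrict coefficients from $\fg$ to the nilpotent cone. Odd cohomology appears at this point.

\begin{thm}\label{thm:kN}
For all $m$ and $d$, there is an isomorphism of $G$-modules
$$H^m(G_{(1)},k[\cN]_d)^{(-1)}\ \simeq\bigoplus_{2j-i=m,\ pa-b=d}\Hom_W\big(\sC_b,(\cT_i)_{a,j}\big).$$
\end{thm}

\begin{proof}
Let $\mathbf R=C^*(G_{(1)},k[\fg])$. Since $k[\fg]$ is free over $J$, the complex $\mathbf R\otimes^L_Jk$ computes $H^*(G_{(1)},k[\cN])$.
Since $J$ has global dimension $\ell$, the $m$-th cohomology of this complex depends only on $\tau_{[m,m+\ell]}\mathbf R$.
Now $\ell\leq h-1\leq2p-4$, and $\mathbf R$ is a retract of $\Cob(E_1)$, whose cohomology is even. By Proposition \ref{prop:split}, this
truncation of $\mathbf R$ is the sum of its shifted cohomology modules in $\cD$. Theorem \ref{thm:kg} then gives
\begin{equation}\label{eq:Tor}
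H^m(G_{(1)},k[\cN])\ \simeq\bigoplus_{2j-i=m}\epsilon\Tor_i^J(F^*\ol A_{*,j},k),
\end{equation}
with polynomial degree raised by $N$. This isomorphism is $\Pi$-equivariant, and $\Pi$ surjects onto $G(k)\times k^\times$. It is therefore an
isomorphism of graded rational $G$-modules.

The $p$-th powers of linear forms on $\ft$ vanish in $\sC$. Indeed, they span a quotient of the reflection representation in $\sC_p$, whereas
that representation occurs in $\sC$ only in degrees equal to the exponents of $W$, which are less than $h$. So $k[\ft]^{(1)}$ acts on $\sC$ through
its augmentation. As $k[\ft]$ is flat over both $J$ and $k[\ft]^{(1)}$, we obtain equivariant isomorphisms
$$\Tor_i^J(F^*\ol A,k)=\Tor_i^{k[\ft]}(F^*\ol A,\sC)=\Tor_i^{k[\ft]^{(1)}}(\ol A^{(1)},\sC)=\cT_i^{(1)}\otimes\sC.$$
Poincar\'e duality gives $\sC_{N-b}\simeq\sC_b^\#\otimes\sgn$, and $\sC_b$ is defined over the prime field. Hence
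$$\epsilon\big((\cT_i)_{a,j}^{(1)}\otimes\sC_{N-b}\big)\ \simeq\ \Hom_W\big(\sC_b,(\cT_i)_{a,j}\big)^{(1)}.$$
On the left side of (\ref{eq:Tor}), this summand has polynomial degree $pa+(N-b)-N=pa-b$.
\end{proof}

The passage to $G_{(2)}$ rests on the following consequence of the formality and induction theorems of Achar and Riche.

\begin{prop}\label{prop:AR}
For all $n$, there is an isomorphism of $G$-modules
$$H^n(G_{(2)},k)^{(-1)}\ \simeq\ \bigoplus_dH^{n-2d}(G_{(1)},k[\cN]_d).$$
\end{prop}

\begin{proof}
For $p>h$, Theorems 1.1 and 1.2 of \cite{AR} provide a functor from the derived category of $G\times\mathbb G_m$-equivariant
coherent sheaves on $\tN$ to the derived category of $G$-modules. It sends $\cO\otimes M$ naturally to $M^{(1)}$, and it induces
isomorphisms on morphism spaces after summing over simultaneous shifts of weight and cohomological degree. Linear functions
on the fibers of $\tN$ thereby acquire degree $2$. Since $R\Gamma(\tN,\cO)=k[\cN]$, we obtain
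$$H^n(G,M^{(1)})\ \simeq\ \bigoplus_dH^{n-2d}(G,k[\cN]_d\otimes M),$$
naturally in the finite dimensional $G$-module $M$. By taking colimits, this extends to all rational $M$. Take $M=k[G/G_{(1)}]$, so that
$M^{(1)}=k[G/G_{(2)}]$, and apply Shapiro's lemma to both sides. Naturality with respect to right translations of $M$ gives $G$-equivariance.
\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be simple and simply connected, and let $p>h$. For every $n\geq0$, there is an isomorphism of $G$-modules
$$H^n(G_{(2)},k)^{(-2)}\ \simeq\bigoplus_{2pa+2j-2b-i=n}\Hom_W\big(\sC_b,\ \Tor_i^{k[\ft\times\ft]}(A,k)_{a,j}\big),$$
where $a,j\geq0$, $\ 0\leq i\leq\ell$, and $0\leq b\leq N$.
\end{thm}

\begin{proof}
Substitute Theorem \ref{thm:kN} in Proposition \ref{prop:AR}. The bound on $i$ comes from Proposition \ref{prop:A}(2).
\end{proof}

\begin{remark}
The coordinates of $x$ and of $y$ contribute copies of $\fg^{\#(2)}$ in degrees $2p$ and $2$. These are the degrees of the generators
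of the symmetric algebra on which the map $\phi_{G,2}$ of \cite{F} is defined. Polynomials in $x$ and $y$ lie in the summands with $i=b=0$.
\end{remark}

Only finitely many $P$-modules occur in Theorem \ref{thm:main}. This is why the bound in the next corollary is uniform in $n$ and $\mu$.
For a dominant weight $\mu$, let $H^0(\mu)$ be the induced $G$-module of highest weight $\mu$, and let $V_\mu$ be the irreducible module over $\bC$.
Set $A^\mu=(A_\bC\otimes V_\mu)^{G_\bC}$.

\begin{cor}\label{cor:good}
For each root system there is a bound $p_0$ such that the following hold for $p>p_0$. Every $H^n(G_{(2)},k)^{(-2)}$ has a good filtration.
The multiplicity of $H^0(-w_0\mu)$ in it equals $\dim H^n(G,H^0(\mu)^{(2)})$, and this is the coefficient of $u^n$ in
$$\sum_{a,j,b,i}\dim_\bC\Hom_W\big(\sC_{b,\bC},\ \Tor_i^{\bC[\ft\times\ft]}(A^\mu,\bC)_{a,j}\big)\ u^{2pa+2j-2b-i}.$$
\end{cor}

\begin{proof}
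The complex $R\Gamma(Z,\cK)$ is defined over $\bZ$ and commutes with derived base change. Its cohomology is finite over $P_\bZ$.
Throughout the proof, we invert finitely many primes as needed. By generic freeness and Ginzburg's theorem, we may assume that
this complex is an algebra in degree $0$, free over the base and stable under $W$. It specializes to $A$ by Proposition \ref{prop:A}.
So does the action of $W$, which is determined by its effect on $P$ and on $\ft\times\ft$.
By generic freeness again, each of the finitely many modules $M=\Hom_W(\sC_b,\cT_i)$ is the specialization of a finite bigraded
equivariant module which is free over the base. In particular, its character is the same as in characteristic $0$.

Over $\mathbb Q$, such a module has a finite equivariant resolution with terms $P\otimes M_s$, where each $M_s$ is finite dimensional.
For large $p$, this resolution specializes to a resolution of $M$ in which every $M_s$ is a sum of modules $H^0(\mu)$. The module $P$ has
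a good filtration, and so do its tensor products with the $M_s$ \cite[II.4.21, II.4.22]{J1}. Cokernels of injections between modules with
good filtrations have good filtrations \cite[II.4.17]{J1}. Hence $M$ has a good filtration in every bidegree, with the multiplicities of characteristic $0$.

Now apply Theorem \ref{thm:main}. The good filtrations force the Lyndon-Hochschild-Serre spectral sequence for $G_{(2)}\subset G$ to
collapse, giving
$$H^n(G,H^0(\mu)^{(2)})=\big(H^n(G_{(2)},k)^{(-2)}\otimes H^0(\mu)\big)^G.$$
The dimension of this space is the multiplicity of $H^0(-w_0\mu)$.
\end{proof}

We evaluate this formula for the groups which contain the restrictions to $SL_n$ of the universal classes $e_1^{(1)}$, $e_2$ of \cite{FS}.
For a partition $\lambda$ of $n$, let $r(\lambda)$ be its number of rows, and let $f_\lambda(u)=\sum_b[\sC_b:\lambda]\,u^b$ be its fake degree.
Write $\mathsf s_\nu(q,t)$ for a Schur polynomial in two variables.

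\begin{prop}\label{prop:SLn}
Let $V$ be the natural module for $SL_n$, and let $p>p_0$. The Poincar\'e polynomial of $\Ext^*_{SL_n}(V^{(2)},V^{(2)})$ is
$$\sum_{a+j<n}u^{2pa+2j}\ +\ \sum_\lambda u^{(2p+1)(r(\lambda)-1)}\ \mathsf s_{(\lambda_1-1,\lambda_2-1)}(u^{2p},u^2)\ f_\lambda(u^{-2}),$$
where $\lambda$ runs through the partitions of $n$ with $\lambda_2\geq1\geq\lambda_3$.
\end{prop}

\begin{proof}
We work over $\bC$ and replace $\mathfrak{sl}_n$ by $\mathfrak{gl}_n$. This adjoins the same two variables to $A$ and to $\bC[\ft\times\ft]$, so
it does not change the Tor groups. By Corollary \ref{cor:good}, we must compute these groups for $M=(A\otimes\mathfrak{gl}_n)^G$.

Let $O=\bC[\mathsf x,\mathsf y]$, $Q=O\otimes\bC[\ft\times\ft]$, and $I_c=(\mathsf x-\ol x_c,\ \mathsf y-\ol y_c)\subset Q$ for $1\leq c\leq n$.
Substituting the matrices $x,y$ for $\mathsf x,\mathsf y$ embeds $Q/\bigcap I_c$ in $M$. Conversely, an element of $M$ is determined by its
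restriction to $\ft\times\ft$, which is a diagonal matrix $(f_c)$. At a point where $(\ol x_c,\ol y_c)=(\ol x_{c'},\ol y_{c'})$, the centralizer of
the pair is connected and contains the corresponding $GL_2$. It fixes the finitely many points of $\operatorname{Spec}A$ over that pair, so $f_c=f_{c'}$ there.
The ideals $I_c$ are generated by disjoint sets of variables, and thus generate a distributive lattice. By the Chinese remainder theorem,
$(f_c)$ lifts to $Q$. Therefore $M=Q/\bigcap I_c$. For the same reason, $\bigcap I_c=I_1\otimes^L_Q\cdots\otimes^L_QI_n$.

It follows that $M\otimes^L_{\bC[\ft\times\ft]}\bC$ is the cone of the map $K^{\otimes n}\to O$, where $K=(O\to O^2)$ resolves the ideal
$\mathfrak m=(\mathsf x,\mathsf y)$ and $W$ permutes the factors. Record bidegrees by $q^at^j$. In homological degree $i$, the multiplicity complex
of $\lambda$ in $K^{\otimes n}$ is free on generators with character $(qt)^i\mathsf s_{\lambda/1^i}(q,t)$.
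For $\lambda=(n)$ this complex resolves $\mathfrak m^n$, which gives $\Tor_0=O/\mathfrak m^n$ and the first sum.

Let $r=r(\lambda)\geq2$. The complex vanishes unless $\lambda_3\leq1$. In that case its generators lie in degrees $r-2$, $r-1$, $r$, with characters
$$(qt)^{r-1}\mathsf s_\nu,\qquad(qt)^{r-1}(q+t)\,\mathsf s_\nu,\qquad(qt)^r\mathsf s_\nu,$$
where $\nu=(\lambda_1-1,\lambda_2-1)$. Away from the origin, $K$ is quasi-isomorphic to a line bundle, so the complex is exact there.
Since $O$ has depth $2$, its homology lies only in degree $r-2$. Taking the Euler characteristic, we see that $\lambda$ occurs
only in $\Tor_{r-1}$, with character $(qt)^{r-1}\mathsf s_\nu$. This gives the second sum.
\end{proof}

For $SL_2$ the polynomial is $1+u^2+u^{2p-1}+u^{2p}$. For $SL_3$ there are eleven classes, of degrees
$$0,\ 2,\ 4,\quad2p-1,\ 2p,\ 2p+1,\ 2p+2,\quad4p-4,\ 4p-3,\ 4p-1,\ 4p.$$

\section{Questions}
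\label{sec:questions}

Our computation leaves the following matters open.

\begin{question}
How is the product on $H^*(G_{(2)},k)$ expressed in terms of Theorem \ref{thm:main}? Is the quotient by the nilradical
isomorphic to $k[V_2(G)]_{red}$?
\end{question}

\begin{question}
Can one take $p_0=h$ in Corollary \ref{cor:good}?
\end{question}

\begin{question}
For $SL_n$ over $\bC$, does each irreducible representation of $W$ occur in only one $\cT_i$, as it does in the proof of Proposition \ref{prop:SLn}?
If so, Euler characteristics determine all the multiplicities in Corollary \ref{cor:good}.
\end{question}

\begin{question}
Is there an analogue of Theorem \ref{thm:kg} for $H^*(G_{(1)},A)$, and does it lead to the cohomology of $G_{(3)}$?
\end{question}

\begin{thebibliography}{KSTY}

\bibitem[AR]{AR} P. Achar, S. Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. 214 (2018).

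\bibitem[AS]{AS} P. Achinger, J. Suh, \emph{Some refinements of the Deligne-Illusie theorem}, Algebra Number Theory 17 (2023).

\bibitem[AJ]{AJ} H. Andersen, J. Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. 269 (1984).

\bibitem[B]{B} C. Bendel, \emph{Cohomology of algebraic groups, Lie algebras, and finite groups of Lie type}, arXiv:2209.01140.

\bibitem[BNP]{BNP} C. Bendel, D. Nakano, C. Pillen, \emph{Third cohomology for Frobenius kernels and related structures}, Proc. Sympos. Pure Math. 92 (2016).

\bibitem[BM]{BM} R. Bezrukavnikov, I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008).

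\bibitem[DI]{DI} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[F]{F} E. Friedlander, \emph{Cohomology of unipotent group schemes}, arXiv preprint, February 2017.

\bibitem[FP]{FP} E. Friedlander, B. Parshall, \emph{Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. 108 (1986).

\bibitem[FS]{FS} E. Friedlander, A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997).

\bibitem[Gi]{Gi} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. 161 (2012).

\bibitem[Gu]{Gu} S. Gunningham, \emph{Generalized Springer theory for $D$-modules on a reductive Lie algebra}, Selecta Math. 24 (2018).

\bibitem[HK]{HK} R. Hotta, M. Kashiwara, \emph{The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. 75 (1984).

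\bibitem[J1]{J1} J. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[J2]{J2} J. Jantzen, \emph{Nilpotent orbits in representation theory}, in Lie Theory, Progr. Math. 228, Birkh\"auser, 2004.

\bibitem[KSTY]{KSTY} M. Kaneda, N. Shimada, M. Tezuka, N. Yagita, \emph{Cohomology of infinitesimal algebraic groups}, Math. Z. 205 (1990).

\bibitem[K]{K} B. Keller, \emph{On the cyclic homology of ringed spaces and schemes}, Doc. Math. 3 (1998).

\bibitem[N]{N} N. Ngo, \emph{Cohomology for Frobenius kernels of $SL_2$}, J. Algebra 396 (2013).

\bibitem[P]{P} O. Propp, Ph.D. thesis, Massachusetts Institute of Technology, 2023.

\bibitem[SY]{SY} J. Sempliner, X. Yang, \emph{On the normality of the commuting scheme}, arXiv:2609.27360.

\bibitem[SFB]{SFB} A. Suslin, E. Friedlander, C. Bendel, \emph{Infinitesimal 1-parameter subgroups and cohomology}, and \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997).

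\bibitem[Ta]{Ta} R. Tange, \emph{On the first restricted cohomology of a reductive Lie algebra and its Borel subalgebras}, Ann. Inst. Fourier 69 (2019).

\bibitem[To]{To} B. Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. 167 (2018).

\bibitem[vdK]{vdK} W. van der Kallen, \emph{Infinitesimal fixed points in modules with good filtration}, Math. Z. 212 (1993).

\end{thebibliography}

\end{document}
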